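\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\std}{\mathrm{std}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Global sections on spherical space forms]{Global surfaces of section for dynamically convex Reeb flows on spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every dynamically convex Reeb flow on a closed $3$-manifold with finite fundamental group has a closed orbit binding a rational open book of global surfaces of section whose page is a disk (lens spaces), an annulus (prism manifolds) or a torus with one hole (all other cases). No flow on these manifolds has a section of larger Euler characteristic. If the group is not cyclic, all three exceptional fibers of a Seifert fibration are closed Reeb orbits. We obtain optimal bounds for the Conley--Zehnder indices of these orbits. No non-degeneracy is assumed. The results follow from a theorem about flows on $S^3$ invariant under an arbitrary finite subgroup of $U(2)$. In the H\'enon--Heiles system, that theorem gives eight periodic orbits which are fibers of one Hopf fibration.
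\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A global surface of section turns a three-dimensional flow into a surface map, and the reduction is most useful when the surface is simple. Hofer, Wysocki and Zehnder \cite{HWZ98} proved that a dynamically convex Reeb flow on $S^3$ has the simplest section there is: a disk, bounded by an orbit of Conley--Zehnder index $3$.

Symmetries and regularization of collisions lead from $S^3$ to its quotients. Hryniewicz and Salom\~ao \cite{HS} extended the theorem to $\R P^3$, and Schneider \cite{Sch} extended it to the standard lens spaces $L(p,1)$. In these results the boundary of the disk covers an orbit $P$ exactly $p$ times, and $P^p$ has index $3$. Using embedded contact homology, Shibata \cite{Shi1} found disk-like sections on $L(p,p-1)$ for non-degenerate dynamically convex forms. The case of a general lens space is posed as a question in \cite{Sch,Shi2}. Without convexity, sections exist for generic Reeb flows \cite{CDHR,CM}, and the preprint \cite{Birk} removes the genericity assumption. These general existence statements do not prescribe the topology of the section.

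Here we treat all closed $3$-manifolds with finite fundamental group. The main case is that of a non-cyclic group, for instance the Poincar\'e homology sphere. Disk-like sections cannot exist there, and we know of no earlier result saying what replaces them. We show that dynamical convexity always gives a section, bounded by a single orbit, with the largest Euler characteristic that the fundamental group allows. The index $3$ is replaced by an explicit bound, which is optimal. Lens spaces are covered by the same argument.

\subsection{The search for the binding orbit}
It is known which orbits of a dynamically convex flow on $S^3$ or on a lens space bound disk-like sections \cite{Hry,HLS,HS}. The difficulty is to produce an orbit of the right knot type in the quotient. Contact homology detects orbits in prescribed free homotopy classes, see \cite{DN} for subgroups of $SU(2)$, but a homotopy class does not determine a knot.

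We work in the universal cover. As in \cite{HWZ03,HSS}, we place $S^3$ in $\C P^2$ and stretch the neck along it. The almost complex structures are invariant under the symmetry group, so they cannot be assumed generic. We follow the holomorphic lines joining the origin to the points at infinity with exceptional isotropy. Their limits could a priori have many ends, or multiply covered ones. We control them with one auxiliary plane, through a typical point at infinity, whose end is an unknotted orbit of index $3$. Every other limit curve links that end positively at each of its punctures, while two lines have intersection number one. This leaves room for only one puncture. The resulting cylinders form a concordance from a union of Hopf fibers to a link of closed orbits, and Stallings' theorem on lower central series \cite{Sta} lets us identify this link.

\subsection{Basic concepts and main results}
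Let $\lambda$ be a contact form on a closed connected $3$-manifold $M$, oriented by $\lambda\wedge d\lambda$. We write $\xi=\ker\lambda$, $X_\lambda$ for the Reeb vector field and $\varphi_t$ for its flow. Closed orbits may be multiply covered unless they are called simple. The form is \emph{dynamically convex} if $c_1(\xi)$ vanishes on $\pi_2(M)$ and every contractible closed orbit $P$ has Conley--Zehnder index $\mu(P)\ge3$.

A \emph{rational global surface of section} for a flow is a compact connected immersed surface with the following properties. Its boundary covers a link $K$ of closed orbits, its interior is embedded in $M\setminus K$ transversally to the flow, and every trajectory in $M\setminus K$ meets it at arbitrarily large positive and negative times.

Given a link $K$ of closed Reeb orbits, let $M_K$ be the compact manifold obtained by replacing each point of $K$ with its oriented circle of normal directions. We call these circles meridians. The linearized flow extends $\varphi_t$ smoothly to $M_K$.

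\begin{definition}
An \emph{adapted rational open book} with binding $K$ is a fibration $M_K\to\R/\Z$ with connected fibers, called pages, whose differential is positive on $X_\lambda$ and along the meridians.
\end{definition}

Each page is then a rational global surface of section with bounded return time.

Let $\lambda_0=\frac12\operatorname{Im}(\bar z\,dz+\bar w\,dw)$ on $\C^2$, and let $\xi_\std$ be its kernel on $S^3$. Let $\ell=\C P^1$ be the set of complex lines in $\C^2$. The circles $F_y=y\cap S^3$, $y\in\ell$, are the orbits of $\lambda_0$. A \emph{Hopf fibration} is the image of this oriented fibration under an orientation-preserving diffeomorphism of $S^3$.

Let $G\subset U(2)$ be finite, and let $Z\subset G$ be its subgroup of scalar matrices. The stabilizer $G_y$ of $y\in\ell$ acts on the line $y$ by a character $\chi_y$, and $G_y=G_{y^\perp}$. Put
\begin{equation}\label{eq:q}
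\E=\{y\in\ell: G_y\neq Z\},\qquad q_y=\inf\{q\in\Z_{>0}:\chi_{y^\perp}=\chi_y^{\,q}\}\quad(y\in\E).
\end{equation}
The finite set $\E$ consists of the eigenlines of the non-scalar elements of $G$. We have $q_y=\infty$ exactly when a non-trivial element fixes $F_y$ pointwise. Otherwise $G_y$ is generated, in suitable unitary coordinates, by $\operatorname{diag}(e^{2\pi i/p},e^{2\pi iq_y/p})$, where $p=|G_y|$ and $2\le q_y\le p$.

The next lemma is a consequence of known classification theorems, see Appendix~\ref{app:A}.

\begin{lemma}\label{lem:std}
If $\pi_1(M)$ is finite and $\lambda$ is dynamically convex, then $(M,\lambda)$ is isomorphic to $(S^3/G,f\lambda_0)$ for a finite subgroup $G\subset U(2)$ acting freely on $S^3$ and a positive function $f$.
\end{lemma}

The classification of finite subgroups of $PU(2)\cong SO(3)$ gives three cases.
\begin{itemize}
\item[(A)] $G$ is cyclic. Then $M$ is the lens space $L(p,q)$, the quotient of $S^3$ by $\operatorname{diag}(e^{2\pi i/p},e^{2\pi iq/p})$, with $1\le q\le p$ coprime. Let $q'\in\{1,\dots,p\}$ be the inverse of $q$ modulo $p$.
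\item[(D)] $G/Z$ is dihedral of order $2n\ge4$, and $M$ is a prism manifold.
\item[(E)] $G/Z$ is $A_4$, $S_4$ or $A_5$.
\end{itemize}
In cases (D) and (E) the set $\E$ consists of three $G$-orbits. Choose representatives $y_1,y_2,y_3$ so that the numbers $a_i=|G_{y_i}/Z|$ are non-decreasing. The triple $(a_1,a_2,a_3)$ is $(2,2,n)$ in case (D), and $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$ in case (E).

\begin{theorem}\label{thm:main}
Let $\lambda$ be a dynamically convex contact form on a closed connected $3$-manifold $M$ with finite fundamental group.
\begin{itemize}
\item[(i)] Some simple closed orbit $P$ binds an adapted rational open book whose page is a disk in case {\rm(A)}, an annulus in case {\rm(D)}, and a torus with one hole in case {\rm(E)}. No flow on $M$ has a rational global surface of section of larger Euler characteristic.
\item[(ii)] In case {\rm(A)}, the boundary of the disk covers $P$ exactly $p$ times, and
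\[
\mu(P^p)\le 2\min\{q,q'\}+1.
\]
\item[(iii)] In cases {\rm(D)} and {\rm(E)}, $M$ has a Seifert fibration over $S^2$ whose exceptional fibers are three closed Reeb orbits $P_1,P_2,P_3=P$, of multiplicities $a_1,a_2,a_3$. The first contractible iterate of $P_i$ has index at most $2q_{y_i}+1$. Some fiber $P_0$, regular or exceptional, is a closed Reeb orbit whose first contractible iterate has index $3$. Every non-empty union of the orbits $P_0,\dots,P_3$ binds an adapted rational open book.
\end{itemize}
\end{theorem}

For $M=L(p,1)$ this is the main theorem of \cite{Sch}. The assumption on $\pi_1(M)$ cannot be dropped. The geodesic flow of a flat torus is vacuously dynamically convex, and none of its closed orbits is rationally null-homologous.

We deduce Theorem~\ref{thm:main} from a statement in which the action need not be free. A \emph{Hopf orbit} is a simple unknotted closed orbit in $S^3$ with self-linking number $-1$. We say that $g$ \emph{shifts} a closed orbit $\beta:\R/T\Z\to S^3$ by $e^{2\pi i\theta}$ if $g\beta(t)=\beta(t+\theta T)$ for all $t$.

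\begin{theorem}\label{thm:sym}
Let $G\subset U(2)$ be any finite subgroup, and let $\lambda=f\lambda_0$, $f>0$, be a $G$-invariant dynamically convex contact form on $S^3$. There is a $Z$-invariant Hopf orbit $\gamma$ with $\mu(\gamma)=3$ for which the following holds. If $\gamma$ is not $G$-invariant, as is always the case for non-abelian $G$, then there are pairwise distinct Hopf orbits $\beta_y$, $y\in\E$, such that:
\begin{itemize}
\item[(i)] $g\beta_y=\beta_{gy}$ for all $g\in G$, and every $g\in G_y$ shifts $\beta_y$ by $\chi_y(g)$;
\item[(ii)] $\mu(\beta_y)\le2q_y+1$;
\item[(iii)] all the orbits $\beta_y$ and $g\gamma$ are fibers of one $G$-invariant Hopf fibration.
\end{itemize}
\end{theorem}

\subsection{An application}
A compact hypersurface in $\C^2$ which encloses the origin and has positive definite second fundamental form is dynamically convex \cite{HWZ98}. Counting the points of $\E$ in Theorem~\ref{thm:sym}, and using Theorem~\ref{thm:Hry} below, we obtain the following.

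\begin{corollary}
Suppose that such a hypersurface is invariant under a non-abelian finite group $G\subset U(2)$. Let $N=2n+2$, $14$, $26$ or $62$ according as $G/Z$ is dihedral of order $2n$, $A_4$, $S_4$ or $A_5$. Then the hypersurface carries $N$ closed characteristics which form a $G$-invariant $(N,N)$ torus link. Each of them bounds a disk-like global surface of section.
\end{corollary}

Near a non-degenerate minimum of a Hamiltonian, periodic orbits with these symmetries are the nonlinear normal modes of Montaldi, Roberts and Stewart \cite{MRS}. The corollary says that their whole configuration is present on every strictly convex invariant level.

\subsection{An example}
The index bounds cannot be lowered.

\begin{proposition}\label{prop:sharp}
Let $G\subset U(2)$ be finite, and let $n_y$, $y\in\E$, be integers, constant on $G$-orbits, with $2\le n_y\le q_y$. There is a $G$-invariant dynamically convex form $f\lambda_0$ with the following properties for each $y\in\E$. The circle $F_y$ is a closed orbit of index $2n_y+1$, and the only $G_y$-invariant unknotted simple closed orbits are $F_y$ and $F_{y^\perp}$.
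\end{proposition}

\begin{proof}
For $y\in\E$ take unitary coordinates with $y=\{w=0\}$. Near $F_y$ replace the unit sphere by $\{|z|^2+h_y(|w|^2)=1\}$. Here $h_y$ depends only on $n_y$ and satisfies
\[
h_y(r)=r\ \text{ for }r\ge\epsilon,\qquad 1\le h_y'\le h_y'(0)=n_y-\tfrac12 .
\]
For small $\epsilon$ the modifications lie in disjoint thin cones. They give a $G$-invariant star-shaped hypersurface, which we identify radially with $S^3$. In the modified part the trajectories are the curves $t\mapsto(e^{it}z,e^{ih_y'(|w|^2)t}w)$.

We compute rotation numbers in the global frame $(-\bar w,\bar z)$, see Section~\ref{sec:cz}. The orbit $F_y$ has rotation number $n_y+\frac12$, and hence index $2n_y+1$. Every other simple orbit in the modified part is a $(k,l)$ torus knot with $1\le l/k<n_y$. The flow preserves the direction of $\xi$ tangent to the invariant torus. This direction is spanned by $izw(-\bar w,\bar z)$, so the rotation number is $k+l\ge2$. The unmodified orbits have rotation number $2$. Thus the form is dynamically convex.

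An orbit projects in $\ell$ to a point or to a small circle centered at a point of $\E$. If the orbit is $G_y$-invariant, this point or center is $y$ or $y^\perp$, say $y$. If the orbit is also unknotted and different from $F_y$, it has type $(1,l)$ with $l<q_y$. Invariance then gives $\chi_{y^\perp}=\chi_y^{\,l}$, contrary to \eqref{eq:q}.
\end{proof}

For this flow, a family of Hopf orbits satisfying Theorem~\ref{thm:sym}(i) must be $\beta_y=F_y$. So all the finite bounds in Theorem~\ref{thm:sym}(ii) are attained simultaneously, and there is no bound when $q_y=\infty$. In a lens space, the binding of an open book with disk pages lifts to a $G$-invariant unknot. Hence the bound in Theorem~\ref{thm:main}(ii) is optimal for every $(p,q)$. In particular, index $3$ can be guaranteed only when $q=1$; compare \cite[Remark 1.6]{Sch}.

\section{The H\'enon--Heiles Hamiltonian}

Write $z=u_1+iv_1$ and $w=u_2+iv_2$, and consider
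\[
H=\frac{v_1^2+v_2^2}{2}+\frac{u_1^2+u_2^2}{2}+u_1^2u_2-\frac{u_2^3}{3}.
\]
For $0<c<1/6$ the compact component $S_c$ of $H^{-1}(c)$ is strictly convex \cite[Theorem 2.2]{Sch}. The cubic term is $\frac13\operatorname{Im}(u_1+iu_2)^3$, so $H$ is invariant under the symmetry group $G\subset O(2)\subset U(2)$ of an equilateral triangle. This group is non-abelian and does not act freely on $S_c$.

The set $\E$ has eight points. The $(+1)$-eigenlines of the three reflections have $q_y=\infty$. Their three $(-1)$-eigenlines, and the two eigenlines of the rotations, have $q_y=2$. Theorem~\ref{thm:sym} and Lemma~\ref{lem:book} below give the following.

\begin{corollary}
For every $0<c<1/6$, the level $S_c$ carries eight Hopf orbits which are fibers of a $G$-invariant Hopf fibration. Every non-empty union of them binds an adapted rational open book. The five orbits with $q_y=2$ have index at most $5$.
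\end{corollary}

Eight symmetric orbits can also be found by shooting \cite{CPR}, and two of those are shown in \cite{Sch} to bind open books. The corollary adds the type of the whole link and the index bounds. It uses nothing about $H$ except symmetry and convexity.

\section{Preliminaries}

This section collects the facts about indices, open books and holomorphic curves that enter the proof.

\subsection{The Conley--Zehnder index}\label{sec:cz}
A closed orbit $P$ and a frame $\tau$ of $\xi$ along it determine an index $\mu_\tau(P)$ and a transverse rotation number $\rho_\tau(P)$. For degenerate orbits we use the lower semicontinuous index of \cite{HWZ98}; see also \cite[Section 2]{Hry}. The rotation number is homogeneous under iteration, and it decreases by $k$ if the frame is given $k$ positive twists. For $k\in\Z$,
\begin{equation}\label{eq:cz}
\rho_\tau>k\iff\mu_\tau\ge2k+1,\qquad \rho_\tau<k\implies\mu_\tau\le2k-1.
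\end{equation}
The last implication is an equivalence for non-degenerate orbits.

On $S^3$ we omit $\tau$ when it is the global frame $(-\bar w,\bar z)$. By \eqref{eq:cz},
\begin{equation}\label{eq:it}
\mu(P)\ge3\implies\mu(P^m)\ge2m+1 .
\end{equation}
In particular, an orbit of index $3$ in $S^3$ is simple if all shorter orbits have index at least $3$.

\subsection{Hopf orbits and open books}
The Seifert framing of a Hopf orbit $\gamma$ has winding number $1$ in the global frame. So $\gamma$ has rotation number $\rho(\gamma)-1$ in the Seifert framing.

\begin{theorem}[Hryniewicz {\cite[Theorems 1.7 and 1.8]{Hry}}]\label{thm:Hry}
For a dynamically convex contact form on $S^3$, every Hopf orbit binds an open book whose pages are embedded disk-like global surfaces of section. The orbit through a fixed point of the return map of such a disk is a Hopf orbit.
\end{theorem}

Thus a Hopf orbit links positively with every geometrically distinct closed orbit, and an orbit which links it once is again a Hopf orbit. The following consequence is proved in Appendix~\ref{app:B} by the method of Schwartzman, Fried and Sullivan \cite{Fri,HrySFS}.

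\begin{lemma}\label{lem:book}
Let $G\subset U(2)$ be finite and act freely on $S^3$, and let $f\lambda_0$ be dynamically convex on $M=S^3/G$. A non-empty link $K\subset M$ whose preimage in $S^3$ consists of Hopf orbits binds an adapted rational open book.
\end{lemma}

\subsection{Pseudo-holomorphic curves}
We consider finite energy punctured spheres in almost complex $4$-manifolds with cylindrical ends, with non-degenerate asymptotic orbits. None of the following facts requires a generic almost complex structure.

\begin{itemize}
\item[(F1)] An end asymptotic to $P$ is the graph of a section $U(s,t)$ of $\xi$ along $P$. Let $U,V$ describe two ends of the same sign at $P$; either may be trivial or multiply covered. Then $U-V$ vanishes identically or has no zeros for large $|s|$. In the second case its winding number is at most $\lfloor\mu(P)/2\rfloor$ at a positive end, and at least $\lceil\mu(P)/2\rceil$ at a negative end \cite{HWZ2,Sie1}.

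\item[(F2)] Distinct somewhere injective curves have isolated positive intersections, which persist under perturbation. A somewhere injective $C^\infty_{\rm loc}$-limit of embedded curves is embedded \cite{McD,MW}.

\item[(F3)] Let $(a,u)$ be a curve in $\R\times S^3$ with one positive and $k$ negative punctures. If its $d\lambda$-area is zero, it covers a trivial cylinder. Otherwise let $w_+,w_1,\dots,w_k$ be the winding numbers of its ends. Then $w_+-\sum w_i+k-1\ge0$, and equality implies that $u$ is an immersion transverse to $X_\lambda$ \cite{HWZ2}.

\item[(F4)] For an immersed punctured sphere $C$ with $e$ ends of even index, define $c_N(C)$ by $2c_N(C)=\ind(C)-2+e$. If $c_N(C)<0$, the normal Cauchy--Riemann operator is injective, and $C$ is isolated in its moduli space. If $\ind(C)>c_N(C)$, the moduli space near $C$ is a smooth manifold of dimension $\ind(C)$ \cite{Wen}.

\item[(F5)] An embedded plane in $\R\times S^3$ asymptotic to a simple orbit of index $3$ is disjoint from its non-trivial $\R$-translates. Indeed, its generalized self-intersection number is zero by the adjunction formula of \cite{Sie2}.
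\end{itemize}

\section{Proof of the main results}

Fix a finite group $G\subset U(2)$. Let $\Sigma\subset S^3$ be the set of points with non-trivial isotropy. It is the union of the circles $F_y$ with $q_y=\infty$, and these are closed orbits of every invariant contact form. Put $M^\circ=(S^3\setminus\Sigma)/G$.

After multiplying by a constant, we may assume that $\lambda=f\lambda_0$ with $0<f<1$. We call such a form \emph{good} if it is $G$-invariant and non-degenerate, and:
\begin{itemize}
\item[(G1)] every closed orbit of period at most $\pi$ has index at least $3$;
\item[(G2)] every Hopf orbit of index $3$ and period at most $\pi$ links positively with every geometrically distinct closed orbit of period at most $\pi$.
\end{itemize}
We first study good forms, and then approximate a dynamically convex form by good ones.

\subsection{The non-degenerate case}

\begin{proposition}\label{prop:nd}
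Let $\lambda$ be good. There are a point $x\in\ell\setminus\E$ and closed orbits $\beta_y$ of period at most $\pi$, indexed by $y\in Y=\E\cup Gx$ and not necessarily simple or distinct, with the following properties.
\begin{itemize}
\item[(a)] We have $g\beta_y=\beta_{gy}$, and every $g\in G_y$ shifts $\beta_y$ by $\chi_y(g)$. If $F_y\subset\Sigma$, then $\beta_y=F_y$.
\item[(b)] The orbit $\beta_x$ is a Hopf orbit of index $3$. Each $\beta_y$ is an iterate of $\beta_x$ or satisfies $\lk(\beta_y,\beta_x)=1$.
\item[(c)] If the orbits $\beta_y$, $y\in Y'\subset Y$, are simple and pairwise distinct, then they form an oriented link concordant to $\bigcup_{y\in Y'}F_y$.
\item[(d)] If $y\in\E$, $q_y<\infty$ and $\beta_y$ is disjoint from $\Sigma$, then $\mu(\beta_y)\le2q_y+1$.
\end{itemize}
\end{proposition}

\subsubsection{Stretching the neck}
Give $\C P^2=\C^2\cup\ell$ the Fubini--Study form $\omega$ for which lines have area $\pi$. A radial map identifies the complement of $\ell$ symplectically and equivariantly with the open unit ball. So $(S^3,\lambda)$ is the boundary of a $G$-invariant star-shaped domain $\Omega\subset\C P^2\setminus\ell$.

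Choose a $G$-invariant $\omega$-compatible almost complex structure $J$ which is standard near $\ell$ and cylindrical for $\lambda$ near $\partial\Omega$. Let $W$ be $\C P^2\setminus\operatorname{int}\Omega$ with a negative cylindrical end attached. We identify $W\setminus\ell$ equivariantly with $\R\times S^3$, along rays, so that $J$ is cylindrical for $\lambda$ near $-\infty$ and for $\lambda_0$ near $+\infty$. The following condition on $J$ will be used only for (d).
\begin{itemize}
\item[(R)] Every embedded finite energy cylinder in $\R\times M^\circ$ with one positive and one negative end, both at non-degenerate orbits in $M^\circ$, has non-negative Fredholm index.
\end{itemize}
A generic invariant $J$ satisfies (R), by the usual transversality argument \cite{HWZ3,WenSFT}. Indeed, such a cylinder crosses the region where $J$ can be varied. Surjectivity of the universal linearized operator needs only variations supported near one point of the cylinder in that region, and these lift to $G$-invariant variations. Compactness of $M^\circ$ plays no role.

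Inserting a neck $[-R,R]\times S^3$ along $\partial\Omega$ gives $G$-invariant tame structures $J_R$ on $\C P^2$. By Gromov's theorem \cite{Gro}, two distinct points lie on a unique $J_R$-holomorphic sphere of degree one. These $J_R$-lines are embedded, and two different ones meet exactly once.

By \cite{BEHWZ}, a sequence of $J_R$-lines with $R\to\infty$ has a subsequence converging to a holomorphic building of genus zero. Its top level lies in $W$, its intermediate levels in $\R\times S^3$, and its bottom level in the completion of $\Omega$. Let $C$ be a non-constant curve in $W$ whose ends have periods $T_i$. Integrating $\omega$ outside $\Omega$ and $d\lambda$ in the negative end, Stokes' theorem gives
\begin{equation}\label{eq:area}
\sum T_i\le\pi\,(C\cdot\ell),\qquad C\cdot\ell\ge1 .
\end{equation}
Hence the top level has exactly one non-constant component $C$, and $C\cdot\ell=1$. This component is somewhere injective, and therefore embedded by (F2). If the lines reach the middle of the neck, then $C$ has a puncture. It then belongs to the set
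\[
\M=\left\{\begin{array}{c}\text{embedded finite energy spheres }C\subset W\\ \text{with at least one puncture and }C\cdot\ell=1\end{array}\right\}.
\]
Each curve in $\M$ meets $\ell$ transversally in one point. By \eqref{eq:area} and (G1), its ends have period at most $\pi$ and index at least $3$.

\subsubsection{The curve through a typical point}

\begin{lemma}\label{lem:typ}
For almost every $x\in\ell$, each curve of $\M$ through $x$ has a single puncture, and its asymptotic orbit has index $3$.
\end{lemma}

\begin{proof}
Let $C\in\M$ have ends of indices $\mu_1,\dots,\mu_k\ge3$. Capping them off in $\Omega$ gives the class of a line, so the relative Chern number of $C$ in the global frame is $3$. Therefore
\[
\ind(C)=k-2+6-\sum_i\mu_i,\qquad c_N(C)=1-\sum_i\big(\lceil\mu_i/2\rceil-1\big).
\]
If $k\ge2$, or if some $\mu_i\ge5$, then $c_N(C)<0$ and $C$ is isolated by (F4). The moduli spaces are second countable, so there are only countably many such curves. If $k=1$ and $\mu_1=4$, then $\ind(C)=1>c_N(C)=0$. These curves form a $1$-manifold, on which $C\mapsto C\cap\ell$ is smooth. So the curves of both kinds meet $\ell$ in a set of measure zero.
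\end{proof}

Fix $x\in\ell\setminus\E$ as in Lemma~\ref{lem:typ}.

\begin{lemma}\label{lem:hopf}
Some plane $C_0\in\M$ through $x$ is asymptotic to a Hopf orbit $\gamma$ of index $3$.
\end{lemma}

\begin{proof}
Choose a point $o\in S^3$ lying on no orbit of period at most $\pi$. Take a limit of the $J_R$-lines through $x$ and the point $(0,o)$ in the middle of the neck. By Lemma~\ref{lem:typ}, its top curve $C_0$ is a plane asymptotic to an orbit $\gamma$ of index $3$. By (G1) and \eqref{eq:it}, $\gamma$ is simple.

Since $o\notin\gamma$, some intermediate level is not the trivial cylinder over $\gamma$. The highest such level has just one positive puncture, at $\gamma$. It therefore has a single non-constant component $v=(a,u)$. As $\gamma$ is simple, $v$ has positive $d\lambda$-area. Its $k$ negative ends have period at most $\pi$, so (F1) and (G1) give $w_+\le1$ and $w_i\ge2$. By (F3),
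\[
0\le w_+-\sum_i w_i+k-1\le-k .
\]
Thus $v$ is a plane, $w_+=1$, and $u$ is an immersion transverse to $X_\lambda$. The plane $v$ is somewhere injective because $\gamma$ is simple, so it is embedded by (F2). By (F5), $u$ is injective.

The image of $u$ misses $\gamma$. Otherwise it would contain a small disk crossing $\gamma$ transversally. The loops $u(re^{2\pi it})$ converge to $\gamma$ as $r\to\infty$, so they would meet that disk, contradicting injectivity. Hence for large $r$ the embedded disk $u(\{|\zeta|\le r\})$ is disjoint from $\gamma$, and its boundary is a push-off of $\gamma$ with winding number $1$. It follows that $\gamma$ is unknotted with self-linking number $-1$.
\end{proof}

The plane $C_0$ controls all other curves in $\M$, whether or not they are Fredholm regular.

\begin{lemma}\label{lem:one}
Every $C\in\M\setminus\{C_0\}$ is a plane disjoint from $C_0$. Its asymptotic orbit is an iterate of $\gamma$ or has linking number $1$ with $\gamma$.
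\end{lemma}

\begin{proof}
By (F1), for $s\ll0$ the curves $C_0$ and $C$ do not meet in $(-\infty,s]\times S^3$. They cut $\{s\}\times S^3$ in loops $\zeta_0$ and $\zeta_1,\dots,\zeta_k$, which we orient in the Reeb direction. Truncate the two curves there and close them up by surfaces in the $4$-ball. Both resulting cycles have degree one. Thus
\begin{equation}\label{eq:one}
C\cdot C_0+\sum_{i=1}^k\lk(\zeta_i,\zeta_0)=1 .
\end{equation}

We claim that each linking number is at least $1$. If the orbit $\beta$ at the $i$-th end is geometrically distinct from $\gamma$, then $\lk(\zeta_i,\zeta_0)=\lk(\beta,\gamma)\ge1$ by (G2). Suppose that $\beta=\gamma^m$. Let $U$ describe this end, and let $V$ describe the $m$-fold cover of the end of $C_0$. Since $C\ne C_0$, we have $U\not\equiv V$. The number $\lk(\zeta_i,\zeta_0)$ is the winding number of $U-V$ in the Seifert framing. By (F1) and \eqref{eq:it}, it is at least $\lceil\mu(\gamma^m)/2\rceil-m\ge1$.

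Since $k\ge1$ and $C\cdot C_0\ge0$, equation \eqref{eq:one} forces $k=1$, $C\cap C_0=\emptyset$ and $\lk(\zeta_1,\zeta_0)=1$.
\end{proof}

\subsubsection{The symmetric lines}

\begin{proof}[Proof of Proposition~\ref{prop:nd}]
For $y\in Y$ let $L_y^R$ be the $J_R$-line through the origin and $y$. By uniqueness, $gL_y^R=L_{gy}^R$. Choose one sequence $R\to\infty$ along which all these lines converge. Let $C_y\in\M$ be the top curves of the limits. Then $gC_y=C_{gy}$. The $C_y$ are distinct, since $C_y\cap\ell=\{y\}$. They are pairwise disjoint by (F2), since the lines meet only at the origin. By Lemma~\ref{lem:one}, each $C_y$ is a plane, and $C_x=C_0$. Let $\beta_y$ be the asymptotic orbit of $C_y$. Lemmas~\ref{lem:hopf} and~\ref{lem:one} give (b).

Parametrize $C_y\setminus\{y\}\subset\R\times S^3$ conformally by $\R\times\R/\Z$. Because $J$ is standard near $\ell$ and $C_y$ is transverse to $\ell$, the positive end is asymptotic to the simple orbit $F_y$ of $\lambda_0$. Truncating these disjoint cylinders proves (c).

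An element $g\in G_y$ acts on the cylinder as a conformal map of finite order preserving each end. It is thus a rotation $(s,t)\mapsto(s,t+\theta)$. At the positive end we read off $e^{2\pi i\theta}=\chi_y(g)$. At the negative end we see that $g$ shifts $\beta_y$ by the same number. If a non-trivial element fixes $F_y$ pointwise, then the standard projective line through $0$ and $y$ is a component of its fixed set. This line is $J_R$-holomorphic, so it equals $L^R_y$, and $\beta_y=F_y$. This proves (a).

For (d), write $p=|G_y|$ and $q=q_y$, and take coordinates with $y=\{w=0\}$. The group $G_y$ acts freely on $C_y\setminus\{y\}$, and every other element of $G$ moves this cylinder off itself. The quotient is an embedded cylinder in $\R\times M^\circ$. Let $\bar F$ and $\bar\beta$ be its positive and negative asymptotic orbits. Their $p$-th iterates lift to $F_y$ and $\beta_y$. In particular, $\bar\beta$ is non-degenerate.

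Along $F_y(t)=(e^{2\pi it},0)$ the section $e^{2\pi iqt}\partial_w$ is $G_y$-invariant, so it defines a frame $\tau$ along $\bar F$. The linearized flow of $\lambda_0$ carries $\partial_w$ to $e^{2\pi it}\partial_w$. Hence
\[
\rho_\tau(\bar F)=\frac{1-q}{p}\in(-1,0).
\]
So $\bar F$ is non-degenerate and $\mu_\tau(\bar F)=-1$. Extend $\tau$ over the quotient cylinder. The Fredholm index of that cylinder is $\mu_\tau(\bar F)-\mu_\tau(\bar\beta)$. By (R) we get $\mu_\tau(\bar\beta)\le-1$, that is, $\rho_\tau(\bar\beta)<0$.

The global frame along $F_y$ is $e^{-2\pi it}\partial_w$. So the lift of $\tau$ has winding number $q+1$ in the global frame, at both ends. Consequently $\rho(\beta_y)=p\,\rho_\tau(\bar\beta)+q+1<q+1$, and \eqref{eq:cz} gives $\mu(\beta_y)\le2q+1$.
\end{proof}

\subsection{The degenerate case}
Now let $\lambda=f\lambda_0$, $0<f<1$, be $G$-invariant and dynamically convex.

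\begin{lemma}\label{lem:approx}
There are good forms $\lambda_n$ converging to $\lambda$ in $C^\infty$.
\end{lemma}

\begin{proof}
We first approximate by invariant non-degenerate forms. Let $\kappa$ be an invariant function which equals the squared distance to $\Sigma$ near $\Sigma$. Multiplying $\lambda$ by $1+\epsilon\kappa$ changes the asymptotic operator of each orbit in $\Sigma$ by $\epsilon$ times a definite term of order zero. So for all but countably many small $\epsilon$, these orbits and all their iterates are non-degenerate. Next consider invariant conformal factors which agree with $1$ to second order along $\Sigma$. For each $k$, require that the orbits of period at most $k$ and at distance at least $1/k$ from $\Sigma$ be non-degenerate. This condition is open. It is dense by the usual local perturbation argument \cite[Proposition 6.1]{HWZ98}, carried out in $M^\circ$. Baire's theorem now gives invariant non-degenerate forms $\lambda_n\to\lambda$.

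Closed orbits of $\lambda_n$ of period at most $\pi$ subconverge to closed orbits of $\lambda$. Lower semicontinuity of the index gives (G1) for large $n$.

Suppose that (G2) fails along a subsequence, for Hopf orbits $\gamma_n$ of index $3$ and orbits $\beta_n$ with $\lk(\beta_n,\gamma_n)\le0$. We may assume that $\gamma_n\to\gamma$ and $\beta_n\to\beta$. Then $\mu(\gamma)=3$, so $\gamma$ is simple. It is transversely isotopic to $\gamma_n$ for large $n$, and is therefore a Hopf orbit. If $\beta$ is geometrically distinct from $\gamma$, then $\lk(\beta,\gamma)\le0$, contrary to Theorem~\ref{thm:Hry}.

So $\beta=\gamma^m$. Choose Seifert-framed tubular coordinates $(t,\zeta)\in\R/\Z\times\C$ around $\gamma_n$ which converge to such coordinates around $\gamma$. Then $\beta_n$ is the graph of a nowhere vanishing $m$-periodic solution $\zeta_n\to0$ of an equation $\dot\zeta=V_n(t,\zeta)$, where $V_n(t,0)=0$ and the $V_n$ converge smoothly. A subsequence of $\zeta_n/|\zeta_n(0)|$ converges to a non-zero $m$-periodic solution of the linearized equation along $\gamma$. Its winding number is $m(\rho(\gamma)-1)>0$. This number equals $\lk(\beta_n,\gamma_n)$ for large $n$ in the subsequence, a contradiction.
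\end{proof}

We also need the following topological lemma, which is proved in Appendix~\ref{app:C}.

\begin{lemma}\label{lem:fib}
Let $L=K_0\cup\dots\cup K_m\subset S^3$, $m\ge2$, be a $G$-invariant oriented link containing $\Sigma$. Assume that $L$ is concordant to a union of circles $F_y$. Assume also that $K_0$ binds an open book with disk pages, each of which meets every other $K_i$ once, transversally and positively. Then $L$ is a union of fibers of a $G$-invariant Hopf fibration.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
We begin by noting that \emph{the stabilizer of a simple closed orbit is abelian}. The stabilizer acts on the orbit by time shifts. If this action is faithful, the stabilizer is cyclic. If not, the orbit is the fixed circle $F_y$ of a non-trivial element, and the stabilizer is the diagonalizable group $G_y$.

Apply Proposition~\ref{prop:nd} to the forms $\lambda_n$ of Lemma~\ref{lem:approx}. The resulting points $x_n$ have stabilizer $Z$, so we can index the orbits $\beta_y^n$ by the fixed $G$-set $Y=\E\sqcup G/Z$. After passing to a subsequence, each $\beta_y^n$ converges to a closed orbit $\beta_y$ of $\lambda$. Property (a) passes to the limit.

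Let $\gamma_n\to\gamma$ be the orbits indexed by the identity coset. As in Lemma~\ref{lem:approx}, $\gamma$ is a Hopf orbit of index $3$. It is $Z$-invariant by (a). By the first paragraph, it can be $G$-invariant only if $G$ is abelian. Assume from now on that it is not $G$-invariant.

\emph{The limits are Hopf orbits.} If $\beta_y$ is geometrically distinct from $g\gamma$, then $\beta_y^n$ is not an iterate of $g\gamma_n$ for large $n$. By (b) and equivariance,
\begin{equation}\label{eq:lk}
\lk(\beta_y,g\gamma)=\lk(\beta^n_y,g\gamma_n)=1 .
\end{equation}
Since $\gamma$ has at least two translates, such a $g$ exists for every $y$. So $\beta_y$ is simple, and it is a Hopf orbit by Theorem~\ref{thm:Hry}.

\emph{The orbits $\beta_y$, $y\in\E$, are distinct.} Suppose that $\beta_y=\beta_{y'}$ with $y\ne y'$ in $\E$. Non-scalar elements $g\in G_y$ and $g'\in G_{y'}$ both preserve this orbit, so they commute. They therefore have the same eigenlines, which means that $y'=y^\perp$. By (a), $g$ shifts the simple orbit $\beta_y$ both by $\chi_y(g)$ and by $\chi_{y^\perp}(g)$. Hence its two eigenvalues agree, a contradiction.

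This proves (i). By (a), every component of $\Sigma$ is an orbit $\beta_{y'}$ with $q_{y'}=\infty$. So if $q_y<\infty$, then $\beta_y$ is disjoint from $\Sigma$, and so is $\beta^n_y$ for large $n$. Property (d) and lower semicontinuity give (ii).

\emph{The fibration.} Let $L=\bigcup_{y\in Y}\beta_y$. This is a $G$-invariant link containing $\Sigma$. It has at least three components: either $|\E|\ge3$, or $\E$ consists of two $G$-fixed points and $\gamma$ differs from the two corresponding invariant orbits. Choose $Y'\subset Y$ which lists each component once. The limits are simple and distinct, so for large $n$ the link $\bigcup_{y\in Y'}\beta_y^n$ is isotopic to $L$. By (c), $L$ is concordant to a union of Hopf fibers. By \eqref{eq:lk} and Theorem~\ref{thm:Hry}, Lemma~\ref{lem:fib} applies with $K_0=\gamma$. This proves (iii).
\end{proof}

\subsection{The pages}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
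By Lemma~\ref{lem:std} we may apply Theorem~\ref{thm:sym} to the lift of $\lambda$, with $G$ acting freely.

\emph{Case} (A). If $q=1$, then $G=Z$ and $\gamma$ is $G$-invariant. Otherwise $\E$ consists of the two coordinate axes, which are fixed by $G$ and have $q_y=q$ and $q_y=q'$. In every case, $\gamma$ or one of the $\beta_y$ is a $G$-invariant Hopf orbit $\beta$ of index at most $2\min\{q,q'\}+1$. By Lemma~\ref{lem:book}, $P=\beta/G$ binds an adapted rational open book.

The group $\pi_1(M_P)$ contains $\pi_1(S^3\setminus\beta)\cong\Z$ with finite index. The fundamental group of a page is a free subgroup of infinite index, so it is trivial. The page is thus a disk. Its lift to the exterior of $\beta$ is bounded by a Seifert longitude, so its boundary covers $P$ exactly $p$ times.

\emph{Cases} (D) \emph{and} (E). Here $G$ is non-abelian. Let $B\cong S^2$ be the base of the invariant Hopf fibration. The group $G$ acts on $B$ preserving orientation, and $y\mapsto\beta_y$ is an equivariant injection $\E\to B$. A non-trivial orientation-preserving diffeomorphism of $S^2$ of finite order has exactly two fixed points. Since $|\E|\ge3$, the group $Z$ acts trivially on $B$. Each $g\notin Z$ fixes exactly two points of $\E$, and these are then all its fixed points in $B$.

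It follows that the fibration descends to a Seifert fibration of $M$ over the sphere $B/G$. Its exceptional fibers are the images $P_i$ of the $\beta_{y_i}$, with multiplicities $|G_{y_i}/Z|=a_i$. Let $P_0$ be the image of $\gamma$. The first contractible iterates of $P_0$ and $P_i$ lift to $\gamma$ and $\beta_{y_i}$. Together with Lemma~\ref{lem:book}, this proves (iii).

Consider the open book with binding $P=P_3$. The exterior $M_P$ is Seifert fibered over a disk, with two exceptional fibers. It is the union of two solid tori along a fibered annulus, so
\[
\pi_1(M_P)=\langle\, u,v\mid u^{2}=v^{a_2}\,\rangle .
\]
Up to sign, this group has a unique epimorphism onto $\Z$, and the kernel is the fundamental group of the page. If $a_2=2$, we have the Klein bottle group, and the kernel is infinite cyclic. The page is orientable, so it is an annulus. If $a_2=3$, we have the trefoil group, and the kernel is free of rank two. Moreover $H_1(M_P)=\Z$, and hence $H_1(M_P,\partial M_P)\cong H^2(M_P)=0$. So the fibration $\partial M_P\to\R/\Z$ is surjective on first homology, and its fibers are connected. The page has one boundary component, and is a torus with one hole.

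\emph{Optimality.} Let $S$ be a rational global surface of section for any flow on $M$. The complement of its boundary orbits is the mapping torus of the return map. Thus $\partial S\ne\emptyset$, and $\pi_1(M)$ is a quotient of $\pi_1(S)\rtimes\Z$. The surface $S$ is orientable, being transverse to a flow. If it is a disk, then $\pi_1(M)$ is cyclic. If it is an annulus, then $\pi_1(M)$ has an abelian subgroup of index at most two. The latter is impossible in case (E), since $A_4$, $S_4$ and $A_5$ have no such subgroup.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:std}}\label{app:A}

By Perelman's elliptization theorem \cite{MT}, $M=S^3/G$ as an oriented manifold, with $G\subset SO(4)$ acting freely. The lift of $\lambda$ to $S^3$ is dynamically convex, and hence tight \cite{HWZ99}. So $\xi$ is universally tight.

A $G$-invariant orthogonal complex structure $I$ on $\R^4$ inducing the given orientation defines a co-oriented tight contact structure $\xi_I$ on $M$. By Gray's theorem, it suffices to show that $\xi$ is isotopic to some $\xi_I$. Related results are in \cite{Gad}. We use two classification theorems.
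\begin{itemize}
\item If $G$ is cyclic, a positive universally tight contact structure is isotopic to the standard one, with one of its two co-orientations \cite{Eli,Gir,Hon}. Both have the form $\xi_I$.
\item On a Seifert fibered $L$-space over $S^2$ with three exceptional fibers, positive tight contact structures with isomorphic spin$^c$ structures are isotopic. This classification was completed by Matkovi\v{c} \cite{Mat}. It applies when $G$ is not cyclic, since $S^3/G$ then has such a fibration and is an $L$-space \cite{OS}.
\end{itemize}
It remains to show that the spin$^c$ structure of $\xi$ is that of some $\xi_I$.

The bundle $\R\oplus TM$ is flat with holonomy $G\subset SO(4)$. The manifold $M$ is spin, and $H^2(M;\Z)=\operatorname{Hom}(G,U(1))$. Hence spin$^c$ structures on $M$ correspond bijectively to homomorphisms $G\to\operatorname{Spin}^c(4)$ lifting the inclusion. This correspondence is compatible with passing to subgroups. The stabilizers of unit positive spinors are the canonical lifts of the unitary groups of the complex structures $I$. So a lift comes from some $\xi_I$ exactly when $G$ fixes a non-zero vector in the positive spinor representation $W^+\cong\C^2$.

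Take the lift determined by $\xi$. Applying the cyclic case to $S^3/\langle g\rangle$, we find that every $g\in G$ has eigenvalue $1$ on $W^+$. A commutator acts unitarily with determinant $1$, so it acts trivially. Therefore $W^+$ is a sum of two characters, and $G$ is the union of their kernels. No group is the union of two proper subgroups. So one of the characters is trivial, as required.\qed

\section{Proof of Lemma \ref{lem:book}}\label{app:B}

Let $L\subset S^3$ be the preimage of $K$. For each component $\gamma$ of $L$ choose a closed $1$-form $\eta_\gamma$ on $S^3\setminus\gamma$ representing $\lk(\cdot,\gamma)$. Take it equal to $d\vartheta/2\pi$ near $\gamma$, where $\vartheta$ is the polar angle in Seifert-framed tubular coordinates. It extends smoothly to $S^3_L$.

We claim that $\int\eta_\gamma(X_\lambda)\,d\nu>0$ for every invariant probability measure $\nu$ on $S^3_L$. We may assume that $\nu$ is ergodic. If $\nu$ is carried by the torus over $\gamma$, the integral is $(\rho(\gamma)-1)/T>0$, where $T$ is the period of $\gamma$.

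Otherwise we push $\nu$ forward to $S^3\setminus\gamma$, where $\eta_\gamma(X_\lambda)$ is bounded. Let $D$ be a disk-like global surface of section bounded by $\gamma$. The support of $\nu$ is invariant, so it meets the interior of $D$. Thus some thin flow box $U$ around a small subdisk of $D$ has positive measure. Choose a recurrent point $o\notin D$ for which the time averages of $\eta_\gamma(X_\lambda)$ and of the indicator function of $U$ converge to their integrals. Choose $t_n\to\infty$ with $\varphi_{t_n}(o)\to o$. Close the trajectory segments of length $t_n$ by short arcs missing $D$. The resulting loops cross $D$ only positively, and for large $n$ they cross it at least $ct_n$ times, for some $c>0$. So the integral of $\eta_\gamma$ over them is at least $ct_n$. Dividing by $t_n$ proves the claim.

Average $\sum_\gamma\eta_\gamma$ over $G$. The result descends to a closed form $\eta$ on $M_K$ with rational periods. It is positive along the meridians, and $\eta(X_\lambda)$ has positive integral for every invariant probability measure. Put
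\[
\eta_T=\frac1T\int_0^T\varphi_t^*\eta\,dt .
\]
For large $T$ we have $\eta_T(X_\lambda)>0$ everywhere. Otherwise, a weak limit of the uniform measures on longer and longer trajectory segments would be an invariant measure with non-positive integral.

The form $\eta_T$ is cohomologous to $\eta$. It is still positive along the meridians, because the flow maps meridians to meridians and preserves their orientation. Rescale it so that its group of periods is $\Z$. Integrating it gives a map $M_K\to\R/\Z$ which is a submersion, also on the boundary, and which is surjective on fundamental groups. This is the required fibration with connected fibers.\qed

\section{Proof of Lemma \ref{lem:fib}}\label{app:C}

Let $Q$ be the complement of an open $G$-invariant tubular neighborhood of $L$, and let $\Pi=\pi_1(Q)$. We write $\Gamma_k$ for the terms of the lower central series.

\emph{Step 1: $\Pi$ is residually nilpotent.} The open book gives $\Pi=\Phi\rtimes\Z$. Here $\Phi$, the kernel of $\lk(\cdot,K_0)$, is the fundamental group of a disk with $m$ punctures. The monodromy preserves each puncture. So $\Pi$ acts trivially on $\Phi/\Gamma_2\Phi$, and therefore on every $\Gamma_k\Phi/\Gamma_{k+1}\Phi$. Since $\Pi/\Phi$ is cyclic, $\Gamma_2\Pi=[\Pi,\Phi]\subset\Gamma_2\Phi$. By induction, $\Gamma_k\Pi\subset\Gamma_k\Phi$ for $k\ge2$; compare \cite{FR}. As $\Phi$ is free, $\bigcap_k\Gamma_k\Pi=1$.

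\emph{Step 2: the center of $\Pi$.} Let $t_i\in\Pi$ represent the longitude of $K_i$ which has linking number $+1$ with $K_i$. Let $\Pi_0$ be the group of the union of Hopf fibers to which $L$ is concordant. The inclusions of the two link exteriors into the exterior of the concordance are homology equivalences. By Stallings' theorem \cite{Sta}, they induce isomorphisms
\[
\Pi/\Gamma_k\Pi\cong\Pi_0/\Gamma_k\Pi_0\qquad(k\ge2).
\]
These match meridians and Seifert longitudes up to conjugation. So $t_i$ corresponds to a nearby Hopf fiber, which is central in $\Pi_0$. Thus $t_i$ is central in each $\Pi/\Gamma_k\Pi$, and by Step 1 it is central in $\Pi$.

Every $t_i$ has linking number $1$ with $K_0$, and $\Phi$ has trivial center because $m\ge2$. Hence all the $t_i$ equal one element $t$. We have $\Pi=\Phi\times\langle t\rangle$, and the center of $\Pi$ is $\langle t\rangle$.

\emph{Step 3: an invariant fibration of $Q$.} The linking numbers show that $L$ is not split and that $\partial Q$ is incompressible. In particular, $Q$ is irreducible. Since $\Sigma\subset L$, the group $G$ acts freely on $Q$. So $Q/G$ is a compact orientable irreducible $3$-manifold with non-empty boundary, and is therefore Haken. Its fundamental group contains $\langle t\rangle$ as a normal subgroup. A Haken manifold whose fundamental group has an infinite cyclic normal subgroup is Seifert fibered \cite[Chapter VI]{Jac}. Lift a Seifert fibration of $Q/G$ to $Q$.

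A regular fiber of $Q$ generates a non-trivial cyclic normal subgroup of $\Pi$. This subgroup lies in $\langle t\rangle$, because $\Phi$ has no non-trivial cyclic normal subgroup. The fibers in $\partial Q$ are simple closed curves, so they represent $t^{\pm1}$ and are $(+1)$-longitudes. Since $t$ is not a proper power, there are no exceptional fibers in $Q$.

\emph{Step 4: extension to $S^3$.} The stabilizer $H$ of $K_i$ acts on its tubular neighborhood $N\cong S^1\times D^2$, in suitable coordinates, as a finite subgroup of the torus of rotations. After an isotopy in a collar of $\partial(Q/G)$, the fibration of the torus $\partial N/H$ is linear. The fibers of $\partial N$ are then the orbits of a circle group of rotations. This circle acts freely on $N$, because the fibers are longitudes. Its orbits extend the fibration $H$-invariantly over $N$, with $K_i$ as a fiber.

Do this for one component in each $G$-orbit, and translate by $G$. We obtain a $G$-invariant circle bundle structure on $S^3$, necessarily over $S^2$ and with Euler number $\pm1$. Orient the fibers so that those in $Q$ represent $t$. This agrees with the orientation of $L$, and two fibers have linking number $+1$. The bundle is therefore a $G$-invariant Hopf fibration.\qed

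\end{document}
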